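\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{asss}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\di}{\mathrm d}
\newcommand{\de}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\fz}{\mathfrak z}
\newcommand{\defeq}{\vcentcolon=}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
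\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title[On the locality of optimal transport]{On the locality of optimal transport\\ between log-concave Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Brenier map between two uniformly log-concave measures that are Markov with respect to the same graph. We prove that the influence of one coordinate on another decays exponentially in their graph distance. The rate is explicit and optimal, it depends only on the condition number of the potentials, and the interactions need not be weak. Each component of the map can be recovered, up to an exponentially small error, from a transport problem posed on a ball; on lattices, this makes the Wasserstein distance computable in quasi-polynomial time. In infinite volume, we show that the Monge problem between two stationary fields of this kind has a unique solution, and that this solution is quasi-local. The main step is to prove that the Brenier map is monotone for every scalar product for which the gradients of both potentials are.
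\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a connected graph with distance $d_\Gamma$, and let $\Lambda$ be a set of $N$ of its vertices. On the space of configurations $x=(x^i)_{i\in\Lambda}\in(\R^d)^\Lambda$ we consider two \emph{Gibbs measures}
\begin{equation}\label{eq_gibbs}
\mu(\di x)\propto e^{-V(x)}\,\di x,\qquad \nu(\di y)\propto e^{-W(y)}\,\di y,
\end{equation}
whose \emph{potentials} $V$ and $W$ only couple neighbouring vertices. By Brenier's theorem \cite{Brenier,McCann}, the infimum
\[
\cW_2(\mu,\nu)^2\defeq\inf\bigl\{\E|X-Y|^2:\ X\sim\mu,\ Y\sim\nu\bigr\}
\]
is attained by exactly one coupling. It has the form $Y=T(X)$, where the \emph{Brenier map} $T=(T^i)_{i\in\Lambda}=D\varphi$ is the only gradient of a convex function such that $T_\sharp\mu=\nu$. With normalised potentials, $\varphi$ solves the \emph{Monge--Amp\`ere equation}
\begin{equation}\label{eq_MA}
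\log\det D^2\varphi=W(D\varphi)-V.
\end{equation}

The data of \eqref{eq_MA} are local, but the determinant ties all coordinates together, and $T^i$ depends on every $x^j$ already for Gaussian chains. We are concerned with two questions.
\begin{enumerate}[label=(Q\arabic*),leftmargin=*]
\item Is $T^i$ essentially determined by the coordinates and the interactions near $i$, uniformly in $N$?
\item For stationary fields on an infinite graph, where one minimises the cost per vertex, is the optimal coupling unique, and is it induced by a map which is local in the same sense?
\end{enumerate}

The first question underlies the use of localised transport in high-dimensional inference; see, for instance, \cite{ChengReich}. It is better understood for transports that are not optimal. A Markov structure yields sparse triangular maps \cite{SBM}, and for log-concave Markov fields the score stays approximately local along the noising flow of a diffusion model \cite{GLMRT}; see also \cite{CLT}. These constructions are explicit, while $T$ is not. For $T$, the basic dimension-free result is Caffarelli's theorem \cite{Caff}: if $D^2V\leq\beta$ and $D^2W\geq\alpha>0$, then $T$ is $\sqrt{\beta/\alpha}$-Lipschitz. It has anisotropic extensions and proofs by entropic regularisation \cite{Vald,FGP,ChewiPool,GozSyl}. However, two-sided bounds on $DT$ as a quadratic form leave room for off-diagonal entries of order one. When both measures are Gaussian, $T$ is a matrix function of the data and can be studied with the tools of \cite{DMS}. For general log-concave Gibbs measures we know of no earlier decay estimate for $D_jT^i$.

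The second question originates in the work of Gray, Neuhoff and Shields \cite{GNS}, who extended Ornstein's $\bar d$-distance to general costs. The total cost is infinite, so the theory of transport on Wiener space \cite{FU} does not apply. R\"uschendorf and Sei \cite{RS} exhibited classes of stationary maps that are optimal between a process and its image. The closest result to ours is due to Kolesnikov and Zaev \cite{KZ}, who proved that an optimal stationary map exists for a class of Gibbs measures on the line. They also related existence to ergodicity, which shows that some hypothesis on the marginals is needed.

We answer both questions for uniformly convex potentials. Our starting point is the work of Cirant and Redaelli \cite{CR} on stochastic differential games on sparse networks. They write the monotonicity estimate for two equilibria one player at a time, so that each vertex is controlled by its neighbours. Iterating over spheres, they find that distant players are exponentially unimportant, whatever the time horizon. Optimal transport is also a control problem, but its terminal cost is the unknown multiplier of the constraint $T_\sharp\mu=\nu$. This cost is not sparse, so the vertex-by-vertex inequalities are only available for the data. We therefore sum them with geometric weights, as in Rosen's diagonal concavity \cite{Rosen}, and prove that the resulting \emph{weighted monotonicity} passes from $DV$ and $DW$ to $T$ without any loss.

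To do so we show that weighted monotonicity is preserved by each step of Sinkhorn's algorithm. The strategy of propagating convexity through the entropic problem comes from \cite{FGP,ChewiPool,Conforti}, and the use of covariance inequalities for this purpose from \cite{ChewiPool}. We combine it with the covariance representation of Helffer and Sj\"ostrand \cite{HS}, where exponential weights in the manner of Combes and Thomas \cite{CT} are a classical route to the decay of correlations. What matters here is that the weight does not deteriorate at all, since the number of steps diverges as the regularisation vanishes.

Nothing is claimed for non-convex potentials, for which (Q1) and (Q2) remain open in general. Convexity cannot simply be dropped: a local image of a product measure has decaying correlations, whereas double-well models may have long-range order.

The answer to (Q1) is given by Theorems~\ref{thm_decay} and~\ref{thm_red}, and the answer to (Q2) by Theorem~\ref{thm_monge}. They follow from Theorems~\ref{thm_transfer} and~\ref{thm_stab}, which involve no graph. Section~\ref{sec_ex} shows that the decay rate and our growth condition on the graph are sharp. The proofs are in Section~\ref{sec_proofs}, and rely on three lemmas proved in Section~\ref{sec_lem}.

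\section{Set-up and main results}

\subsection{Locality of the optimal map}
We work with the measures \eqref{eq_gibbs} under the following hypotheses. Inequalities between symmetric matrices are meant in the sense of quadratic forms.

\begin{asss}\label{ass}
The potentials $V$ and $W$ are smooth, and:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item there are $0<\alpha<\beta$ such that $\alpha\leq D^2V\leq\beta$ and $\alpha\leq D^2W\leq\beta$;
\item $D_{ij}V=D_{ij}W=0$ whenever $d_\Gamma(i,j)>1$.
\end{enumerate}
\end{asss}

Interactions of finite range are covered by adding edges to $\Gamma$. The degrees need not be bounded and the Hessians need not be diagonally dominant. We always take the continuous version of $T$, we write $x^A\defeq(x^i)_{i\in A}$, and we set
\[
\kappa\defeq\frac\beta\alpha,\qquad \gamma\defeq\frac{\sqrt\kappa-1}{\sqrt\kappa+1}\in(0,1).
\]

\begin{thm}\label{thm_decay}
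Under Assumptions~\ref{ass}, let $A,B\subset\Lambda$ be non-empty. If $x$ and $\bar x$ coincide outside $B$, then
\begin{equation}\label{eq_decay}
|T^A(x)-T^A(\bar x)|\leq2\sqrt\kappa\,\gamma^{d_\Gamma(A,B)}\,|x-\bar x|.
\end{equation}
In particular, $\|D_jT^i\|_\infty\leq2\sqrt\kappa\,\gamma^{d_\Gamma(i,j)}$ for all $i,j\in\Lambda$.
\end{thm}

The number $\gamma$ is the rate found in \cite{DMS} for the inverse of a banded matrix, so the nonlinearity of \eqref{eq_MA} has no effect on it.

Estimate \eqref{eq_decay} leaves open whether $T^i$ can be found without solving the whole problem. To address this, fix a vertex $0\in\Lambda$ and $r\in\mathbb N$, and let $I\defeq\{j\in\Lambda:\ d_\Gamma(0,j)\leq r\}$. We freeze the coordinates outside $I$ at zero; other values are reached by a translation. The \emph{reduced} potentials are
\begin{equation}\label{eq_reduced}
\hat V(x)\defeq V(x^I,0)+\tfrac\alpha2|x^{\Lambda\setminus I}|^2,\qquad \hat W(y)\defeq W(y^I,0)+\tfrac\alpha2|y^{\Lambda\setminus I}|^2.
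\end{equation}
Their Brenier map $\hat T$ is the identity outside $I$, and on $I$ it solves a transport problem in $(\R^d)^I$. We measure the error in the norms
\begin{equation}\label{eq_norm}
|\xi|_\tau^2\defeq\sum_j\gamma^{2\tau d_\Gamma(0,j)}|\xi^j|^2\geq|\xi^0|^2.
\end{equation}

\begin{thm}\label{thm_red}
Under Assumptions~\ref{ass}, suppose that $|D_jV(0)|,|D_jW(0)|\leq G$ for all $j$, and let $0<\sigma<\tau<1$. Then
\begin{equation}\label{eq_red}
\int|T-\hat T|_\tau^2\,\di\mu\leq C(1+G^2)\,\fz\,\gamma^{2(\tau-\sigma)r},\qquad \fz\defeq\sum_{j\in\Lambda}\gamma^{2\sigma d_\Gamma(0,j)},
\end{equation}
where $C$ depends only on $\alpha$, $\beta$, $d$ and $\tau$.
\end{thm}

On the lattice $\Z^q$ the sum $\fz$ is bounded independently of $\Lambda$. Hence $T^0$ is determined within $\delta$ by a problem of dimension $O(\log^q(1/\delta))$, however large $N$ is. This has an algorithmic consequence. We count as one operation an arithmetic operation or comparison of real numbers, or an evaluation of $e^{-V}$ or $e^{-W}$.

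\begin{cor}\label{cor_alg}
Let $\Gamma=\Z^q$, and let $V$ and $W$ be as in Theorem~\ref{thm_red}. For $\delta\in(0,\frac12)$, a deterministic algorithm computes $N^{-1}\cW_2(\mu,\nu)^2$ within $\delta$ in at most
\[
N\exp\bigl(C\log^{q+1}(1/\delta)\bigr)
\]
operations, where $C$ depends only on $\alpha$, $\beta$, $d$, $q$ and $G$.
\end{cor}

Taking $\delta=\delta_0/N$ gives $\cW_2(\mu,\nu)^2$ itself within $\delta_0$, at a cost which is quasi-polynomial in $N/\delta_0$. A direct discretisation has a cost exponential in $N$.

\subsection{Weighted monotonicity and stability}
Let $M$ be a symmetric positive definite $n\times n$ matrix. We call a subset of $\R^n\times\R^n$ \emph{$M$-monotone} if any two of its points $(x,y)$ and $(\bar x,\bar y)$ satisfy
\[
(y-\bar y)\cdot M(x-\bar x)\geq0.
\]
A possibly multivalued map is $M$-monotone if its graph is. In the next theorem the transport cost is still the \emph{Euclidean} one.

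\begin{thm}\label{thm_transfer}
Let $\mu$ and $\nu$ be probability measures on $\R^n$ with densities $e^{-V}$ and $e^{-W}$, where $V,W\colon\R^n\to\R\cup\{+\infty\}$ are convex and lower semicontinuous. If the subdifferentials $\de V$ and $\de W$ are $M$-monotone, then so is the support of the optimal coupling of $\mu$ and $\nu$.
\end{thm}

\begin{remark}
For a common potential $V$, the hypothesis on the costs in \cite{CR} reads
\[
\bigl(D_iV(x)-D_iV(\bar x)\bigr)\cdot(x^i-\bar x^i)\geq K_0|x^i-\bar x^i|^2-\ell\sum_{j\sim i}|x^j-\bar x^j|^2.
\]
Suppose that the degrees are at most $\mathfrak n$ and that $\omega\defeq\ell\mathfrak n/K_0<1$. Multiplying by $\omega^{d_\Gamma(0,i)}$ and summing over $i$ shows that $DV$ is $M$-monotone for $M=\diag(\omega^{d_\Gamma(0,i)})$. This is the form in which we use their recursion.
\end{remark}

For a smooth function $U$, the map $DU$ is $M$-monotone if and only if $D^2U$ takes values in the closed convex cone
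\[
\cC_M\defeq\{H\text{ symmetric}:\ MH+HM\geq0\}.
\]
Let $\cA_M$ be the convex class of smooth $U$ such that $\alpha\leq D^2U\leq\beta$ and $D^2U\in\cC_M$ everywhere. Set
\[
\langle\xi,\zeta\rangle_\tau\defeq\xi\cdot M^\tau\zeta,\qquad|\xi|^2_\tau\defeq\langle\xi,\xi\rangle_\tau\qquad(\tau\in\R),
\]
which agrees with \eqref{eq_norm} when $M=\diag(\gamma^{2d_\Gamma(0,j)})$. Note that $|\cdot|_{-\tau}$ is the dual norm of $|\cdot|_\tau$.

\begin{thm}\label{thm_stab}
Let $V,W\in\cA_M$, $\tau\in[0,1)$ and $K\defeq\tan\frac{\pi(1+\tau)}4$. Then, for all $x,\bar x\in\R^n$,
\begin{equation}\label{eq_bilip}
\langle T(x)-T(\bar x),x-\bar x\rangle_\tau\geq\frac{|x-\bar x|_\tau^2}{K\sqrt\kappa},\qquad|T(x)-T(\bar x)|_\tau\leq2K\sqrt\kappa\,|x-\bar x|_\tau.
\end{equation}
Moreover, let $\hat T$ be the Brenier map for any other pair $\hat V,\hat W\in\cA_M$, and let $\mu_s\propto e^{-(1-s)V-s\hat V}$ and $\nu_s\propto e^{-(1-s)W-s\hat W}$. Then, for every $p\in[2,\infty]$,
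\begin{equation}\label{eq_stab}
\bigl\||T-\hat T|_\tau\bigr\|_{L^p(\mu)}\leq\frac{4K^3\kappa}\alpha\int_0^1\Bigl(\bigl\||DV-D\hat V|_\tau\bigr\|_{L^p(\mu_s)}+\bigl\||DW-D\hat W|_\tau\bigr\|_{L^p(\nu_s)}\Bigr)\,\di s.
\end{equation}
\end{thm}

When $M$ is the identity and $p=2$, a bound of this type can be derived from the stability of Lipschitz optimal maps \cite{Gigli}. For $p=\infty$, related estimates on the transport between a log-concave measure and a perturbation of it appear in \cite{CPS,KMP}. The weights are what makes \eqref{eq_stab} a local statement.

\subsection{The Monge problem for stationary fields}
Let now $\Gamma$ be the Cayley graph of a finitely generated group, such as $\Z^q$. We denote the identity element by $0$, and the shifts by $(\vartheta_ix)^j\defeq x^{ij}$. A law is \emph{stationary} if it is invariant under all shifts, acting diagonally in the case of a coupling.

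Let $V_0$ and $W_0$ be smooth functions of finitely many coordinates which vanish at the zero configuration. For finite $\Lambda\subset\Gamma$, put
\[
V_\Lambda(x)\defeq\sum_{i\in\Gamma}V_0\bigl(\vartheta_i(x^\Lambda,0)\bigr),
\]
and define $W_\Lambda$ in the same way. We suppose that each pair $(V_\Lambda,W_\Lambda)$ satisfies Assumptions~\ref{ass}, with the same $\alpha$ and $\beta$, and that
\begin{equation}\label{eq_growth}
\sum_{j\in\Gamma}\gamma^{2\sigma d_\Gamma(0,j)}<\infty\qquad\text{for some }\sigma\in(0,1).
\end{equation}
Condition \eqref{eq_growth} always holds on $\Z^q$, and on every group of subexponential growth.

Fix $\tau\in(\sigma,1)$, and let $\cH\subset(\R^d)^\Gamma$ be the Hilbert space with norm \eqref{eq_norm}. We regard the Gibbs measures $\mu_\Lambda$ and $\nu_\Lambda$ as measures on $\cH$, by placing independent centred Gaussians of covariance $\alpha^{-1}I_d$ outside $\Lambda$. Accordingly, we extend their Brenier map $T_\Lambda$ by the identity.

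\begin{thm}\label{thm_monge}
In this setting, the following hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item As $\Lambda\uparrow\Gamma$, the measures $\mu_\Lambda$ and $\nu_\Lambda$ converge weakly to stationary measures $\mu$ and $\nu$ with finite second moments, and $T_\Lambda$ converges pointwise on $\cH$ to a map $T$.
\item $T$ is a bi-Lipschitz bijection of $\cH$ which commutes with the shifts and pushes $\mu$ to $\nu$. It satisfies \eqref{eq_decay} for all finite $A$ and $B$.
\item There is $c>0$ such that every stationary coupling $(X,Y)$ of $\mu$ and $\nu$ satisfies
\begin{equation}\label{eq_monge}
\E|X^0-Y^0|^2\geq\E|X^0-T^0(X)|^2+c\,\E|Y^0-T^0(X)|^2.
\end{equation}
In particular, $Y=T(X)$ is the only optimal stationary coupling.
\end{enumerate}
\end{thm}

The group need not be amenable, so the boundary of a large set need not be negligible.

\section{Examples}\label{sec_ex}

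The first two examples concern sharpness. The third has an unbounded Hessian.

\begin{example}
Let $\Gamma$ be a cycle, $\Lambda$ its whole vertex set, $d=1$, and
\[
V(x)=\frac\alpha2|x|^2,\qquad W(y)=\frac{\alpha}{2(1-\gamma)^2}\sum_i(y^{i+1}-\gamma y^i)^2.
\]
Since $\frac{1+\gamma}{1-\gamma}=\sqrt\kappa$, Assumptions~\ref{ass} hold. If $\vartheta$ is the cyclic shift, then
\[
T=(1-\gamma)(1-\gamma\vartheta)^{-1/2}(1-\gamma\vartheta^{-1})^{-1/2}.
\]
Both binomial series have positive coefficients. Keeping a single term, we get
\[
D_rT^0\geq(1-\gamma)\binom{2r}r4^{-r}\gamma^r\geq\frac{1-\gamma}{2\sqrt r}\,\gamma^r\qquad\text{for }1\leq r\leq N/2.
\]
Thus, for every $\kappa>1$, the rate $\gamma$ in \eqref{eq_decay} cannot be replaced by a smaller one.
\end{example}

\begin{example}
Let $\Gamma$ be the $(k+1)$-regular tree, $k\geq2$, and let
\[
V_\Lambda(x)=\frac12|x|^2,\qquad W_\Lambda(y)=\frac12|y|^2-J\sum_{\{i,j\}\subset\Lambda,\ i\sim j}y^iy^j-\sum_{i\in\Lambda}y^i,\qquad0<J<\frac1{2\sqrt k}.
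\]
The adjacency operator has norm $2\sqrt k$, so we can take $\alpha=1-2J\sqrt k$ and $\beta=1+2J\sqrt k$. Then $\gamma+\gamma^{-1}=(J\sqrt k)^{-1}$. Condition \eqref{eq_growth} amounts to $k\gamma^2<1$, that is, to $J<\frac1{k+1}$.

On the other hand, $\int y^0\,\di\nu_\Lambda=\sum_{l\geq0}J^lw_l$, where $w_l$ is the number of walks of length $l$ in $\Lambda$ starting from $0$. Since $w_l\uparrow(k+1)^l$, this mean diverges as $\Lambda\uparrow\Gamma$ if $J\geq\frac1{k+1}$, while the variance stays below $\alpha^{-1}$. In this family, the conclusion of Theorem~\ref{thm_monge} therefore holds exactly when \eqref{eq_growth} does.
\end{example}

\begin{example}
Let $\Gamma$ have degrees at most $\mathfrak n$, let $\mu$ be the standard Gaussian, and let
\[
W(y)=\frac{m^2}2|y|^2+\frac J2\sum_{\{i,j\}\subset\Lambda,\ i\sim j}|y^i-y^j|^2+\sum_{i\in\Lambda}U_i(y^i),\qquad m,J>0,
\]
with arbitrary convex $U_i\colon\R^d\to\R$. The choice $U_i=\lambda|\cdot|^4$ gives the single-well lattice $\phi^4$ model. The quadratic part satisfies Assumptions~\ref{ass} with $\kappa=1+2J\mathfrak n/m^2$. The subdifferential of the last sum, like $DV$, is monotone for every choice of weights on the vertices. Moreover, $T$ is $m^{-1}$-Lipschitz by Caffarelli's theorem. Hence the proof of Theorem~\ref{thm_decay} applies, and gives
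\[
\|D_jT^i\|_\infty\leq2m^{-1}\gamma^{d_\Gamma(i,j)}
\]
uniformly in $\Lambda$ and in the $U_i$'s.
\end{example}

\section{Proofs of the main results}\label{sec_proofs}

We first prove the two abstract theorems, and then their consequences on graphs. For $\eps>0$ and a strongly convex $\psi$, define
\[
\cS\psi(x)\defeq\eps\log\int e^{(x\cdot y-\psi(y))/\eps}\,\di y,\qquad m_x^\psi(\di y)\defeq e^{(x\cdot y-\psi(y)-\cS\psi(x))/\eps}\,\di y.
\]
The function $\cS\psi$ is smooth. The probability measure $m^\psi_x$ has mean $D\cS\psi(x)$ and covariance matrix $\eps D^2\cS\psi(x)$, and its potential has Hessian $\eps^{-1}D^2\psi$.

Let $a$ be the positive root of $\kappa a^2=\eps\beta a+1$, and let $b\defeq\kappa a$. Then
\begin{equation}\label{eq_ab}
a=\eps\alpha+b^{-1},\qquad b=\eps\beta+a^{-1},\qquad(a,b)\to(\kappa^{-1/2},\kappa^{1/2})\quad\text{as }\eps\to0.
\end{equation}
Normalising $V$ and $W$ so that $e^{-V}$ and $e^{-W}$ have unit mass, we define the \emph{Sinkhorn iterates} by
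\begin{equation}\label{eq_sink}
\psi_0\defeq\tfrac a2|\cdot|^2,\qquad\varphi_k\defeq\eps V+\cS\psi_k,\qquad\psi_{k+1}\defeq\eps W+\cS\varphi_k.
\end{equation}
By Lemma~\ref{lem_sink}, their Hessians lie between $a$ and $b$, and
\begin{equation}\label{eq_limit}
T=\lim_{\eps\to0}\lim_{k\to\infty}D\varphi_k\qquad\text{locally uniformly}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm_transfer}]
Suppose first that $V,W\in\cA_M$. Let $\psi$ be smooth, with $a\leq D^2\psi\leq b$ and $D^2\psi\in\cC_M$ everywhere. Lemma~\ref{lem_cov}, applied to $m^\psi_x$ with $P=M$, gives for each $\xi$ a field $F$ such that
\[
\eps\,\xi\cdot MD^2\cS\psi(x)\xi\geq\eps^{-1}\int F\cdot MD^2\psi\,F\,\di m_x^\psi\geq0.
\]
Hence $D^2\cS\psi\in\cC_M$ everywhere. Since $\cC_M$ is a convex cone containing the identity, induction yields
\begin{equation}\label{eq_cone}
D^2\psi_k,\ D^2\cS\psi_k,\ D^2\varphi_k,\ D^2\cS\varphi_k\in\cC_M\qquad\text{for all }k\text{ and }\eps.
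\end{equation}
So $D\varphi_k$ is $M$-monotone, and by \eqref{eq_limit} so is $T$.

In the general case, consider the Moreau envelope $V_l(x)\defeq\inf_z\{V(z)+\frac l2|x-z|^2\}$, $l\geq1$. It is convex, its gradient is $l$-Lipschitz, and $p=DV_l(x)$ belongs to $\de V(x-p/l)$. With $\bar p=DV_l(\bar x)$, the $M$-monotonicity of $\de V$ gives
\[
(p-\bar p)\cdot M(x-\bar x)\geq l^{-1}(p-\bar p)\cdot M(p-\bar p)\geq0.
\]
Convolve $V_l$ with an even mollifier supported in the ball of radius $1/l$, which increases it by at most $1/(2l)$, and then add $|x|^2/(2l)$. The result belongs to $\cA_M$ with $\alpha=l^{-1}$ and $\beta=l+l^{-1}$.

Now $V_l\uparrow V$, and $e^{-V_1}$ is integrable because $V$ grows at least linearly. By dominated convergence, the corresponding measures converge weakly to $\mu$. We proceed likewise for $W$. Every weak limit point of the optimal couplings has cyclically monotone support, so it is the optimal coupling of $\mu$ and $\nu$. Each point of its support is a limit of points of the approximating supports, and these are $M$-monotone by the first part.
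\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_stab}]
By \eqref{eq_cone}, Lemma~\ref{lem_cone} applies to $D^2\varphi_k$. Integrating its bounds along segments and using \eqref{eq_ab} and \eqref{eq_limit}, we get \eqref{eq_bilip}.

For \eqref{eq_stab}, we first take $\hat V=V$, write $g\defeq\hat W-W$, and prove that
\begin{equation}\label{eq_target}
\bigl\||T-\hat T|_\tau\bigr\|_{L^p(\mu)}\leq\frac{2K^2\sqrt\kappa}\alpha\int_0^1\bigl\||Dg|_\tau\bigr\|_{L^p(\nu_s)}\,\di s.
\end{equation}
In the first three steps we assume that $Dg$ is bounded.

\smallskip
\emph{Step 1: the effect of $\cS$.} Run \eqref{eq_sink} with $W$ replaced by the normalised potential $W_s\in\cA_M$ of $\nu_s$, so that the iterates depend on $s\in[0,1]$. If $\psi$ is any of the $\varphi_k$'s or $\psi_k$'s, differentiation under the integral sign gives
\begin{equation}\label{eq_ds}
\de_s\cS\psi(x)=-\int\de_s\psi\,\di m^\psi_x,\qquad\xi\cdot D\de_s\cS\psi(x)=-\eps^{-1}\Cov_{m^\psi_x}(\xi\cdot y,\de_s\psi).
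\end{equation}
This is justified by induction. Indeed, by the Poincar\'e inequality for $m^\psi_x$, if $\de_s\psi$ is Lipschitz uniformly in $s$, then so is $\de_s\cS\psi$.

For a family $\psi$ of this kind, set
\[
\Theta[\psi](y)\defeq\sup_{\xi\neq0}\frac{\bigl(\xi\cdot D\de_s\psi(y)\bigr)^2}{\langle\xi,D^2\psi(y)\xi\rangle_{-\tau}}.
\]
The denominator is positive by \eqref{eq_cone} and Lemma~\ref{lem_cone}. Apply Lemma~\ref{lem_cov} to $m^\psi_x$, with $P=M^{-\tau}$. By \eqref{eq_ds} and the Cauchy--Schwarz inequality,
\begin{align*}
\bigl(\xi\cdot D\de_s\cS\psi(x)\bigr)^2&=\eps^{-2}\Bigl(\int F\cdot D\de_s\psi\,\di m_x^\psi\Bigr)^2\\
&\leq\int\Theta[\psi]\,\di m^\psi_x\ \cdot\ \eps^{-2}\int\langle F,D^2\psi\,F\rangle_{-\tau}\,\di m^\psi_x\\
&\leq\int\Theta[\psi]\,\di m^\psi_x\ \cdot\ \langle\xi,D^2\cS\psi(x)\xi\rangle_{-\tau}.
\end{align*}
In other words,
\begin{equation}\label{eq_ThetaS}
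\Theta[\cS\psi](x)\leq\int\Theta[\psi]\,\di m_x^\psi.
\end{equation}

\smallskip
\emph{Step 2: the effect of the potentials.} Adding $\eps V$ leaves the numerator of $\Theta$ unchanged and increases the denominator, so
\begin{equation}\label{eq_ThetaV}
\Theta[\varphi_k]\leq\Theta[\cS\psi_k].
\end{equation}
Next, fix $\xi\neq0$, and let $Q_0\defeq\eps\langle\xi,D^2W_s\,\xi\rangle_{-\tau}$ and $Q_1\defeq\langle\xi,D^2\cS\varphi_k\,\xi\rangle_{-\tau}$. Since $D^2\cS\varphi_k\leq a^{-1}$, Lemma~\ref{lem_cone} gives
\[
Q_0\geq\frac{\eps\alpha}K|\xi|_{-\tau}^2,\qquad0<Q_1\leq\frac Ka|\xi|_{-\tau}^2,\qquad\text{so}\qquad\frac{Q_0}{2Q_1}\geq\theta\defeq\frac{\eps\alpha a}{2K^2}.
\]
By the Cauchy--Schwarz inequality,
\[
\frac{(\eps\,\xi\cdot Dg+\xi\cdot D\de_s\cS\varphi_k)^2}{Q_0+Q_1}\leq\frac{\eps^2(\xi\cdot Dg)^2}{Q_0/2}+\frac{(\xi\cdot D\de_s\cS\varphi_k)^2}{Q_1+Q_0/2},
\]
and therefore
\begin{equation}\label{eq_ThetaW}
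\Theta[\psi_{k+1}]\leq\frac{2\eps K}\alpha|Dg|_\tau^2+\frac1{1+\theta}\,\Theta[\cS\varphi_k].
\end{equation}

\smallskip
\emph{Step 3: passage to the limit.} Since $\Theta[\psi_0]=0$, inequalities \eqref{eq_ThetaS}--\eqref{eq_ThetaW} show that $\Theta[\varphi_k]$ and $\Theta[\psi_k]$ are bounded uniformly in $k$ and $s$. Let $\lambda_s$ and $\lambda_s'$ be their respective pointwise upper limits as $k\to\infty$. Let $(X,Y)$ have law $\pi^\eps$, the coupling of $\mu$ and $\nu_s$ given by Lemma~\ref{lem_sink}. By that lemma, the measures in \eqref{eq_ThetaS} converge in total variation to the conditional laws of $\pi^\eps$. The reverse Fatou lemma then gives
\[
\lambda_s(X)\leq\E[\lambda_s'(Y)\mid X],\qquad\lambda'_s(Y)\leq\frac{2\eps K}\alpha|Dg(Y)|_\tau^2+\frac1{1+\theta}\,\E[\lambda_s(X)\mid Y].
\]
Conditional expectations are contractions of $L^{p/2}$, so
\begin{equation}\label{eq_lambda}
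\|\lambda_s\|_{L^{p/2}(\mu)}\leq\frac{1+\theta}\theta\,\frac{2\eps K}\alpha\bigl\||Dg|_\tau\bigr\|^2_{L^p(\nu_s)}=(1+\theta)\frac{4K^3}{\alpha^2a}\bigl\||Dg|_\tau\bigr\|^2_{L^p(\nu_s)}.
\end{equation}
By duality and Lemma~\ref{lem_cone}, $|D\de_s\varphi_k|^2_\tau\leq Kb\,\Theta[\varphi_k]$. Hence
\[
\lim_{k\to\infty}\bigl|D\varphi_k|_{s=1}-D\varphi_k|_{s=0}\bigr|_\tau\leq\int_0^1(Kb\lambda_s)^{1/2}\,\di s.
\]
We take the $L^p(\mu)$ norm, and use Minkowski's inequality, \eqref{eq_lambda} and $b/a=\kappa$. Letting $\eps\to0$, so that $\theta\to0$, we obtain \eqref{eq_target} from \eqref{eq_limit} and Fatou's lemma.

\smallskip
\emph{Step 4: unbounded $Dg$.} Only $p<\infty$ needs attention. In this step constants may depend on everything but $R$. Let $\chi\colon[0,\infty)\to[0,1]$ be smooth, compactly supported and equal to $1$ near $0$. For $R\geq1$, set
\[
\chi_R(y)\defeq\chi\bigl(R^{-1}\log(1+|y|^2)\bigr),\qquad g_R\defeq\chi_Rg.
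\]
We have $|D^l\chi_R|\leq CR^{-1}(1+|y|)^{-l}$ for $l=1,2$, while $g$ and $Dg$ grow at most quadratically and linearly. So $D^2(W+g_R)$ differs from the convex combination $(1-\chi_R)D^2W+\chi_RD^2\hat W$ by $O(1/R)$, uniformly. If $C'$ is large enough, then $W_R\defeq W+C'R^{-1}|\cdot|^2$ and $W_R+g_R$ both belong to $\cA_M$, with $\beta$ replaced by $\beta+O(1/R)$.

Apply \eqref{eq_target} to this pair and let $R\to\infty$. The right-hand side converges by dominated convergence, since $|Dg_R|\leq C(1+|y|)$ and $W_R+sg_R\geq W\wedge\hat W$. The Brenier maps converge locally uniformly by Remark~\ref{rmk_conv}. Fatou's lemma gives \eqref{eq_target} in general.

\smallskip
\emph{Step 5: changing the source.} Let $\tilde T$ be the Brenier map from $\mu$ to $\nu_1$. Then \eqref{eq_target} bounds $T-\tilde T$. The inverses $\tilde T^{-1}$ and $\hat T^{-1}$ are the Brenier maps from $\nu_1$ to $\mu$ and to $\mu_1$, so \eqref{eq_target} also bounds their difference in $L^p(\nu_1)$. Finally, with $y=\tilde T(x)$, estimate \eqref{eq_bilip} gives
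\[
|\tilde T(x)-\hat T(x)|_\tau=\bigl|\hat T(\hat T^{-1}y)-\hat T(\tilde T^{-1}y)\bigr|_\tau\leq2K\sqrt\kappa\,|\hat T^{-1}y-\tilde T^{-1}y|_\tau.
\]
Since $\tilde T_\sharp\mu=\nu_1$, the triangle inequality yields \eqref{eq_stab}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_decay}]
Let $f\colon\Lambda\to\Z$ be $1$-Lipschitz for $d_\Gamma$. We claim that
\begin{equation}\label{eq_sparse}
V,W\in\cA_M\qquad\text{for}\quad M\defeq\diag\bigl(\gamma^{2f(i)}I_d\bigr).
\end{equation}
For a symmetric matrix $H$, let $H^f$ be the symmetric part of $M^{1/2}HM^{-1/2}$. Then $H\in\cC_M$ if and only if $H^f\geq0$, and
\[
H^f_{ij}=\tfrac12\bigl(\gamma^{f(i)-f(j)}+\gamma^{f(j)-f(i)}\bigr)H_{ij}.
\]
Let $H$ be a value of $D^2V$ or $D^2W$. On its non-zero blocks the factor above is $1$ if $f(i)=f(j)$, and $\frac12(\gamma+\gamma^{-1})=\frac{\kappa+1}{\kappa-1}$ otherwise. With the orthogonal matrix $O\defeq\diag((-1)^{f(i)}I_d)$, this means that
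\[
H^f=\frac{\kappa H-OHO}{\kappa-1}\geq\frac{\kappa\alpha-\beta}{\kappa-1}=0,
\]
which proves \eqref{eq_sparse}.

Let $r\defeq d_\Gamma(A,B)$ and $f\defeq d_\Gamma(\cdot,A)\wedge r$. By Theorem~\ref{thm_transfer}, $T$ is $M$-monotone. By \eqref{eq_ab} and \eqref{eq_limit}, it is Lipschitz with constant $L=\sqrt\kappa$. The Jacobian $H$ of any mollification of $T$ is therefore symmetric, with $0\leq H\leq L$ and $H^f\geq0$. If $\xi$ and $\zeta$ are unit vectors supported in $A$ and $B$, then
\[
0\leq(\xi\pm\zeta)\cdot H^f(\xi\pm\zeta)\leq2L\pm(\gamma^r+\gamma^{-r})\,\xi\cdot H\zeta.
\]
Hence $|\xi\cdot H\zeta|\leq2L\gamma^r$. Integrating from $\bar x$ to $x$ and removing the mollification gives \eqref{eq_decay}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_red}]
The reduced potentials satisfy Assumptions~\ref{ass}. By \eqref{eq_sparse} with $f=d_\Gamma(0,\cdot)$, all four potentials belong to $\cA_M$. By Theorem~\ref{thm_stab} and symmetry, it is enough to bound $\int|DV-D\hat V|^2_\tau\,\di\mu_s$ by the right-hand side of \eqref{eq_red}.

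If $d_\Gamma(0,j)<r$, then $D_jV$ depends only on $x^I$, and so $D_jV=D_j\hat V$. Together with Lemma~\ref{lem_cone}, this gives
\[
|DV(x)-D\hat V(x)|_\tau\leq\gamma^{(\tau-\sigma)r}|DV(x)-D\hat V(x)|_\sigma\leq\gamma^{(\tau-\sigma)r}\bigl(2G\sqrt\fz+4K\beta|x|_\sigma\bigr).
\]
Let $U\defeq(1-s)V+s\hat V$. Integration by parts yields $\int\langle DU(x),x\rangle_\sigma\,\di\mu_s=\tr M^\sigma=d\,\fz$. By Lemma~\ref{lem_cone} again,
\[
\langle DU(x),x\rangle_\sigma\geq\frac\alpha K|x|^2_\sigma-G\sqrt\fz\,|x|_\sigma.
\]
Young's inequality now gives
\begin{equation}\label{eq_moment}
\int|x|_\sigma^2\,\di\mu_s\leq C(1+G^2)\,\fz,
\end{equation}
and \eqref{eq_red} follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_alg}]
We have $\cW_2(\mu,\nu)^2=\sum_ic_i$, where $c_i\defeq\int|T^i(x)-x^i|^2\,\di\mu$. It suffices to compute each $c_i$ within $C\delta$, and we may take $i=0$. Let $\sigma=\frac13$ and $\tau=\frac23$, and choose $r\leq C\log(1/\delta)$ so that the right-hand side of \eqref{eq_red} is at most $\delta^2$. Let $\hat\mu$ and $\hat\nu$ be the reduced measures. By \eqref{eq_moment}, the coordinate $0$ has second moment at most $C$ under $\mu$, $\nu$, $\hat\mu$ and $\hat\nu$.

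Apply Theorem~\ref{thm_red} also to the pair $(\frac\alpha2|\cdot|^2,V)$, whose source is unchanged by the reduction. This gives a coupling $(X,\hat X)$ of $\mu$ and $\hat\mu$ with $\E|X-\hat X|_\tau^2\leq\delta^2$. By \eqref{eq_red} and \eqref{eq_bilip}, $\E|T(X)-\hat T(\hat X)|_\tau^2\leq C\delta^2$. So $c_0$ is within $C\delta$ of $\hat c_0\defeq\int|\hat T^0(x)-x^0|^2\,\di\hat\mu$.

The number $\hat c_0$ involves only the coordinates in $I$. We thus regard $\hat\mu$ and $\hat\nu$ as measures on $\R^n$, with $n\leq C\log^q(1/\delta)$. By strong convexity their fourth moments are at most $Cn^2$. Condition each of them on $[-R,R]^n$, freeze the density at the centre of each cell of a grid of mesh $h$, normalise, and move the mass of each cell to its centre. Recall that $\cW_2(m,m')^2\leq2\int|x|^2\,\di|m-m'|$. If $R\geq Cn$ and $nRh\leq1$, the total error in $\cW_2$ is then at most
\[
C\bigl(n/R+n\sqrt{Rh}+h\sqrt n\bigr).
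\]
This is less than $\delta'\defeq\delta^2/\sqrt n$ for some $R$ and $h^{-1}$ polynomial in $n/\delta$. The discrete transport problem has $(n/\delta)^{Cn}$ points, and can be solved in a number of operations polynomial in its size \cite{Orlin}. This is within the stated budget.

Let $(\tilde X,\tilde Y)$ be a discrete optimal coupling. By gluing, there are $X'\sim\hat\mu$ and $Y'\sim\hat\nu$ within $\delta'$ of $\tilde X$ and $\tilde Y$ in $L^2$. In particular $\|X'-Y'\|_{L^2}\leq\cW_2(\hat\mu,\hat\nu)+4\delta'$. We conclude as in \cite{Gigli}. Since $\hat T=D\hat\varphi$ is $\sqrt\kappa$-Lipschitz,
\[
\hat\varphi(x)+\hat\varphi^*(y)-x\cdot y\geq\frac1{2\sqrt\kappa}|y-\hat T(x)|^2,
\]
where $\hat\varphi^*$ is the Legendre transform. Taking expectations,
\[
\E|Y'-\hat T(X')|^2\leq\sqrt\kappa\bigl(\E|X'-Y'|^2-\cW_2(\hat\mu,\hat\nu)^2\bigr)\leq C\sqrt n\,\delta'=C\delta^2.
\]
Hence the computed number $\E|\tilde X^0-\tilde Y^0|^2$ is within $C\delta$ of $\hat c_0$.
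\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_monge}]
\emph{Step 1: construction of the limits.} All the maps $T_\Lambda$ satisfy \eqref{eq_bilip} on $\cH$; let $L\defeq2K\sqrt\kappa$. Let $I_r$ be the ball of radius $r$ about $0$. If $\Lambda\supset I_r$, the reduction \eqref{eq_reduced} turns $T_\Lambda$ into $T_{I_r}$. Also, $D_jV_\Lambda(0)$ and $D_jW_\Lambda(0)$ depend neither on $j\in\Lambda$ nor on $\Lambda$. So \eqref{eq_red} and \eqref{eq_growth} give
\[
\int|T_\Lambda-T_{I_r}|^2_\tau\,\di\mu_\Lambda\leq C\gamma^{2(\tau-\sigma)r}.
\]
Consequently, for every open ball $B_\delta(x)$ of $\cH$,
\begin{equation}\label{eq_cauchy}
|T_\Lambda(x)-T_{I_r}(x)|_\tau\leq2L\delta+C\gamma^{(\tau-\sigma)r}\mu_\Lambda(B_\delta(x))^{-1/2}.
\end{equation}

Suppose for the moment that $\mu_\Lambda$ converges weakly to a measure $\mu$ with full support in $\cH$. Then $\liminf_\Lambda\mu_\Lambda(B_\delta(x))>0$. By \eqref{eq_cauchy}, $T_\Lambda(x)$ converges for every $x$, to a limit $T(x)$ which does not depend on the exhaustion. The map $T$ inherits \eqref{eq_decay} and \eqref{eq_bilip}. Being Lipschitz and strongly monotone on a Hilbert space, it is a bi-Lipschitz bijection. The convergence is uniform on compact sets, so $\nu_\Lambda$ converges weakly to $\nu\defeq T_\sharp\mu$. This measure has full support, and it has a finite second moment if $\mu$ does.

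Our provisional hypothesis holds when $V_0=\frac\alpha2|x^0|^2$, because then $\mu_\Lambda$ is a fixed non-degenerate Gaussian measure on $\cH$. Apply the previous paragraph with this source, and with the given $V_0$ as the target. It shows that the hypothesis holds in general, and that $\mu$ has a finite second moment.

Finally, each $\vartheta_i$ is a bounded operator on $\cH$, with $(\vartheta_i)_\sharp\mu_{i\Lambda}=\mu_\Lambda$ and $\vartheta_i\circ T_{i\Lambda}=T_\Lambda\circ\vartheta_i$. Letting $\Lambda\uparrow\Gamma$, we see that $\mu$ is stationary and that $T$ commutes with the shifts. This proves (i) and (ii).

\smallskip
\emph{Step 2: an identity replacing the convex potential.} Let $(X,Y)$ be a stationary coupling of $\mu$ and $\nu$. Put
\[
X_0\defeq T^{-1}(Y),\qquad\xi\defeq X-X_0,\qquad X_s\defeq X_0+s\xi.
\]
These fields are jointly stationary and square integrable in $\cH$, and both $X_0$ and $X_1=X$ have law $\mu$. We claim that
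\begin{equation}\label{eq_exact}
\int_0^1\E\bigl[T^0(X_s)\cdot\xi^0\bigr]\,\di s=0.
\end{equation}

Let $Z$ be a field of independent standard Gaussians and, for $h>0$, let $S(x)\defeq\E\,T(x+hZ)$. The map $S$ is $L$-Lipschitz, commutes with the shifts, and tends to $T$ uniformly as $h\to0$. It is thus enough to prove \eqref{eq_exact} for $S$. Its partial derivatives
\[
D_jS^i(x)=h^{-1}\E\bigl[T^i(x+hZ)\otimes Z^j\bigr]
\]
are continuous on $\cH$. Moreover, $D_jS^i$ is the transpose of $D_iS^j$, since this holds with the gradients $T_\Lambda$ in place of $T$ and passes to the limit.

The Lipschitz bound gives $\sum_j\gamma^{-2\tau d_\Gamma(0,j)}|D_jS^0|^2\leq C$, whence $\sum_j|D_jS^0||\zeta^j|\leq C|\zeta|_\tau$ for $\zeta\in\cH$. By truncating $\zeta$, we see that the derivative of $S^0$ in the direction $\zeta$ is $\sum_jD_jS^0\zeta^j$. The same bound justifies the exchanges of sums, derivatives and expectations below.

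Shifting by $j^{-1}$ and using the symmetry of the derivatives, we have
\[
\E\bigl[X_s^0\cdot D_jS^0(tX_s)\xi^j\bigr]=\E\bigl[X_s^{j^{-1}}\cdot D_0S^{j^{-1}}(tX_s)\xi^0\bigr]=\E\bigl[\xi^0\cdot D_{j^{-1}}S^0(tX_s)X_s^{j^{-1}}\bigr].
\]
Summing over $j$ yields
\[
\de_s\,\E\bigl[S^0(tX_s)\cdot X_s^0\bigr]=\de_t\Bigl(t\,\E\bigl[S^0(tX_s)\cdot\xi^0\bigr]\Bigr).
\]
Integrate over $(s,t)\in[0,1]^2$. The left-hand side gives zero, because $X_0$ and $X_1$ have the same law. The right-hand side gives the integral in \eqref{eq_exact}, with $S$ in place of $T$.

\smallskip
\emph{Step 3: optimality.} For jointly stationary fields $\zeta$ and $\bar\zeta$, we have
\[
\E\langle\zeta,\bar\zeta\rangle_\tau=\E[\zeta^0\cdot\bar\zeta^0]\sum_j\gamma^{2\tau d_\Gamma(0,j)},
\]
and the sum is finite. Taking expectations in \eqref{eq_bilip} therefore gives
\[
\E\bigl[(T^0(X_s)-Y^0)\cdot\xi^0\bigr]\geq\frac s{K\sqrt\kappa}\,\E|\xi^0|^2,\qquad\E|T^0(X)-Y^0|^2\leq L^2\,\E|\xi^0|^2.
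\]
Combining these with \eqref{eq_exact},
\[
\E|X^0-Y^0|^2-\E|X_0^0-Y^0|^2=-2\,\E[Y^0\cdot\xi^0]\geq\frac{\E|\xi^0|^2}{K\sqrt\kappa}\geq\frac{\E|T^0(X)-Y^0|^2}{K\sqrt\kappa\,L^2}.
\]
This is \eqref{eq_monge}, because $(X_0,Y)$ has the same law as $(X,T(X))$.
\end{proof}

\section{Three lemmas on covariances, weights and Sinkhorn's algorithm}\label{sec_lem}

We now prove the auxiliary results used above; none of them involves the graph. The first is a weighted form of the Helffer--Sj\"ostrand representation \cite{HS}.

\begin{lem}\label{lem_cov}
Let $m\propto e^{-U}$ be a probability measure on $\R^n$ with covariance matrix $\Sigma$, where $U$ is smooth and $0<c_1\leq D^2U\leq c_2$. For every $\xi\in\R^n$ there is $F\in L^2(m;\R^n)$ such that
\begin{equation}\label{eq_HS}
\Cov_m(\xi\cdot y,g)=\int F\cdot Dg\,\di m
\end{equation}
for all Lipschitz functions $g$, and
\begin{equation}\label{eq_HSP}
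\xi\cdot P\Sigma\xi\geq\int F\cdot PD^2U\,F\,\di m
\end{equation}
for all symmetric matrices $P\geq0$.
\end{lem}

\begin{proof}
For a smooth compactly supported vector field $u$, let $D^*u\defeq DU\cdot u-\operatorname{div}u$, so that $\int g\,D^*u\,\di m=\int Dg\cdot u\,\di m$. For two such fields, integrating by parts twice gives
\begin{equation}\label{eq_bochner}
\int D^*u\,D^*v\,\di m=\int\bigl(\tr(Du\,Dv)+u\cdot D^2U\,v\bigr)\,\di m.
\end{equation}
We use the standard fact that $\{D^*Dh:\ h\in C_c^\infty(\R^n)\}$ is dense in the subspace of $L^2(m)$ of functions with zero mean; see, e.g., \cite{CFM}. Choose $h_k\in C^\infty_c(\R^n)$ such that
\[
D^*Dh_k\to\ell\defeq\xi\cdot\Bigl(y-\int y\,\di m\Bigr)\qquad\text{in }L^2(m).
\]
By \eqref{eq_bochner} with $u=v=D(h_k-h_l)$, both $Dh_k$ and $D^2h_k$ converge in $L^2(m)$. Let $F\defeq\lim_kDh_k$. Then \eqref{eq_HS} holds, and choosing $g$ linear gives $\int F\,\di m=\Sigma\xi$.

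By \eqref{eq_bochner} with $u=v=PDh_k$, the sequence $D^*(PDh_k)$ is bounded in $L^2(m)$. Hence
\[
\int D^*Dh_k\,D^*(PDh_k)\,\di m=\int\ell\,D^*(PDh_k)\,\di m+o(1)=\int\xi\cdot PDh_k\,\di m+o(1)\longrightarrow\xi\cdot P\Sigma\xi.
\]
On the other hand, $\tr(D^2h_k\,P\,D^2h_k)\geq0$, so by \eqref{eq_bochner} the first integral is at least $\int Dh_k\cdot PD^2U\,Dh_k\,\di m$. Letting $k\to\infty$ proves \eqref{eq_HSP}.
\end{proof}

The second lemma turns a sign condition for the weight $M$ into two-sided bounds for its smaller powers.

\begin{lem}\label{lem_cone}
Let $H\in\cC_M$ with $0<c_1\leq H\leq c_2$. Let $|\sigma|\leq\tau<1$ and $K=\tan\frac{\pi(1+\tau)}4$. Then, for all $\xi\in\R^n$,
\[
\frac{c_1}K|\xi|_\sigma^2\leq\langle\xi,H\xi\rangle_\sigma\leq Kc_2|\xi|_\sigma^2,\qquad|H\xi|_\sigma\leq2Kc_2|\xi|_\sigma.
\]
\end{lem}

\begin{proof}
Let $H_z\defeq M^{z/2}HM^{-z/2}$ and, for $\zeta\in\mathbb C^n$, let $f(z)\defeq\zeta^*H_z\zeta$. Imaginary powers of $M$ are unitary, so the entire function $f$ is bounded on the strip $|\operatorname{Re}z|\leq1$. On its boundary, $H_z$ is unitarily equivalent to $H_1$ or to the transpose $H_{-1}$ of $H_1$. Both have Hermitian part $\frac12M^{-1/2}(MH+HM)M^{-1/2}\geq0$. By the maximum principle for bounded harmonic functions, $\operatorname{Re}f\geq0$ on the whole strip.

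The map $z\mapsto w=\tan\frac{\pi z}4$ sends the open strip conformally onto the unit disc, and $f(0)$ is real. By Herglotz's theorem, there is a positive measure $\varpi$ of mass $f(0)$ on the circle such that
\[
f(z)=\int\frac{e^{\mathrm it}+w}{e^{\mathrm it}-w}\,\varpi(\di t).
\]
At $z=\sigma$ we have $\frac{1+|w|}{1-|w|}\leq K$, and so
\[
K^{-1}f(0)\leq\operatorname{Re}f(\sigma)\leq|f(\sigma)|\leq Kf(0).
\]
Since $c_1|\zeta|^2\leq f(0)\leq c_2|\zeta|^2$, the choice $\zeta=M^{\sigma/2}\xi$ gives the first two bounds. The last one says that $H_\sigma$ has operator norm at most $2Kc_2$. It holds because the norm of a matrix is at most twice its numerical radius.
\end{proof}

\begin{remark}\label{rmk_conv}
Let $\mu$ have a positive density, and let $T_k$ be equi-Lipschitz gradients of convex functions such that $(T_k)_\sharp\mu\to\nu$ weakly. Then $T_k$ converges locally uniformly to the Brenier map from $\mu$ to $\nu$. Indeed, tightness bounds $T_k(0)$, and every locally uniform limit point is the gradient of a convex function which pushes $\mu$ to $\nu$.
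\end{remark}

The last lemma is essentially known; see \cite{ChewiPool} for the Hessian bounds and \cite{Rusch} for the convergence of the iteration. We include a proof in the form we need.

\begin{lem}\label{lem_sink}
Let $V$ and $W$ be smooth, normalised, and satisfy Assumption~\ref{ass}(a). The iterates \eqref{eq_sink} have the following properties.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item The Hessians of $\varphi_k$ and $\psi_k$ lie between $a$ and $b$. Those of $\cS\varphi_k$ and $\cS\psi_k$ lie between $b^{-1}$ and $a^{-1}$.
\item As $k\to\infty$, $D\varphi_k\to D\varphi^\eps$ and $D\psi_k\to D\psi^\eps$ locally uniformly, where
\[
\pi^\eps\defeq e^{(x\cdot y-\varphi^\eps(x)-\psi^\eps(y))/\eps}\,\di x\,\di y
\]
is a coupling of $\mu$ and $\nu$. For all $x$ and $y$, the measures $m_x^{\psi_k}$ and $m_y^{\varphi_k}$ converge in total variation to the conditional laws $m_x^{\psi^\eps}$ and $m_y^{\varphi^\eps}$ of $\pi^\eps$.
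\item As $\eps\to0$, $D\varphi^\eps\to T$ locally uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
By the Cram\'er--Rao and Brascamp--Lieb inequalities \cite{BL}, a probability measure whose potential has Hessian between $c_1>0$ and $c_2$ has covariance between $c_2^{-1}$ and $c_1^{-1}$. So $a\leq D^2\psi\leq b$ implies $b^{-1}\leq D^2\cS\psi\leq a^{-1}$, and (i) follows by induction from \eqref{eq_ab}.

For (ii), let $\pi_k$ have density $e^{(x\cdot y-\varphi_k(x)-\psi_k(y))/\eps}$. Its marginals are $\mu$ and $\tilde\nu_k\defeq e^{(\psi_{k+1}-\psi_k)/\eps}\nu$. Writing $\KL$ for the relative entropy, we have
\[
\int(\psi_k-\psi_{k+1})\,\di\nu=\eps\KL(\nu\,|\,\tilde\nu_k),
\]
and in the same way $\int(\varphi_k-\varphi_{k+1})\,\di\mu\geq0$. The quantity $\int\varphi_k\,\di\mu+\int\psi_k\,\di\nu$ equals $\eps\KL(\mu\otimes\nu\,|\,\pi_k)$ up to a constant, so it is bounded below. Hence $\sum_k\KL(\nu\,|\,\tilde\nu_k)<\infty$. By Pinsker's inequality $\tilde\nu_k\to\nu$ in total variation, and so $(\pi_k)_k$ is tight.

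By (i), the logarithm of the density of $\pi_k$ has the form $e_k+p_k\cdot z+O(|z|^2)$, with $z=(x,y)$, uniformly in $k$. Choose a ball $B_R$ about the origin with $\pi_k(B_R)\geq\frac12$ for all $k$. If $|p_k|\to\infty$ along a subsequence, then $\pi_k(B_{2R})/\pi_k(B_R)\to\infty$, which is impossible. So $p_k$ is bounded, and then so is $e_k$.

By the Arzel\`a--Ascoli theorem, the functions $\varphi_k(x)+\psi_k(y)$ are precompact in $C^1_{\mathrm{loc}}$. Each limit point defines a coupling of $\mu$ and $\nu$ of the stated form. If $\pi$ and $\pi'$ are two such couplings, then $\log\frac{\di\pi}{\di\pi'}$ is the sum of a function of $x$ and a function of $y$, both of at most quadratic growth. Therefore
\[
\KL(\pi\,|\,\pi')+\KL(\pi'\,|\,\pi)=\int\log\frac{\di\pi}{\di\pi'}\,\di(\pi-\pi')=0,
\]
and the whole sequence converges. The convergence in total variation follows by dominated convergence, since the iterates are uniformly strongly convex.

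For (iii), the marginal conditions read $\varphi^\eps=\eps V+\cS\psi^\eps$ and $\psi^\eps=\eps W+\cS\varphi^\eps$. So both limits are smooth, and they inherit the bounds in (i). If $(X,Y)\sim\pi^\eps$, then $Y$ has conditional mean $D\varphi^\eps(X)-\eps DV(X)$ and conditional covariance at most $\eps/a$, given $X$. Hence $\E|Y-D\varphi^\eps(X)|^2\to0$ as $\eps\to0$, and Remark~\ref{rmk_conv} applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} H.~J. Brascamp and E.~H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. 22 (1976).

\bibitem{Brenier} Y. Brenier, \emph{Polar factorization and monotone rearrangement of vector-valued functions}, Comm. Pure Appl. Math. 44 (1991).

\bibitem{Caff} L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000).

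\bibitem{CPS} V. Calvez, D. Poyato and F. Santambrogio, \emph{Uniform contractivity of the Fisher infinitesimal model with strongly convex selection}, Anal. PDE 18 (2025).

\bibitem{ChengReich} Y. Cheng and S. Reich, \emph{Assimilating data into scientific models: an optimal coupling perspective}, in: Nonlinear Data Assimilation, Springer, 2015.

\bibitem{ChewiPool} S. Chewi and A.-A. Pooladian, \emph{An entropic generalization of Caffarelli's contraction theorem via covariance inequalities}, C. R. Math. Acad. Sci. Paris 361 (2023).

\bibitem{CR} M. Cirant and D.~F. Redaelli, \emph{On the unimportance of distant players in sparse stochastic differential network games}, arXiv:2604.27157 (2026).

\bibitem{CT} J.~M. Combes and L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Comm. Math. Phys. 34 (1973).

\bibitem{Conforti} G. Conforti, \emph{Weak semiconvexity estimates for Schr\"odinger potentials and logarithmic Sobolev inequality for Schr\"odinger bridges}, Probab. Theory Related Fields 189 (2024).

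\bibitem{CFM} D. Cordero-Erausquin, M. Fradelizi and B. Maurey, \emph{The (B) conjecture for the Gaussian measure of dilates of symmetric convex sets and related problems}, J. Funct. Anal. 214 (2004).

\bibitem{CLT} T. Cui, S. Liu and X.~T. Tong, \emph{Stein's method for marginals on large graphical models}, preprint (2024).

\bibitem{DMS} S. Demko, W.~F. Moss and P.~W. Smith, \emph{Decay rates for inverses of band matrices}, Math. Comp. 43 (1984).

\bibitem{FGP} M. Fathi, N. Gozlan and M. Prod'homme, \emph{A proof of the Caffarelli contraction theorem via entropic regularization}, Calc. Var. Partial Differential Equations 59 (2020).

\bibitem{FU} D. Feyel and A.~S. \"Ust\"unel, \emph{Monge--Kantorovitch measure transportation and Monge--Amp\`ere equation on Wiener space}, Probab. Theory Related Fields 128 (2004).

\bibitem{Gigli} N. Gigli, \emph{On H\"older continuity-in-time of the optimal transport map towards measures along a curve}, Proc. Edinb. Math. Soc. 54 (2011).

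\bibitem{GLMRT} G.~A. Gottwald, S. Liu, Y. Marzouk, S. Reich and X.~T. Tong, \emph{Localized diffusion models}, preprint (2025).

\bibitem{GozSyl} N. Gozlan and M. Sylvestre, \emph{Global regularity estimates for optimal transport via entropic regularisation}, preprint (2025).

\bibitem{GNS} R.~M. Gray, D.~L. Neuhoff and P.~C. Shields, \emph{A generalization of Ornstein's $\bar d$ distance with applications to information theory}, Ann. Probab. 3 (1975).

\bibitem{HS} B. Helffer and J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994).

\bibitem{KMP} K.~A. Khudiakova, J. Maas and F. Pedrotti, \emph{$L^\infty$-optimal transport of anisotropic log-concave measures and exponential convergence in Fisher's infinitesimal model}, Ann. Appl. Probab. 35 (2025).

\bibitem{KZ} A.~V. Kolesnikov and D.~A. Zaev, \emph{Optimal transportation of processes with infinite Kantorovich distance: independence and symmetry}, Kyoto J. Math. 57 (2017).

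\bibitem{McCann} R.~J. McCann, \emph{Existence and uniqueness of monotone measure-preserving maps}, Duke Math. J. 80 (1995).

\bibitem{Orlin} J.~B. Orlin, \emph{A faster strongly polynomial minimum cost flow algorithm}, Oper. Res. 41 (1993).

\bibitem{Rosen} J.~B. Rosen, \emph{Existence and uniqueness of equilibrium points for concave $n$-person games}, Econometrica 33 (1965).

\bibitem{Rusch} L. R\"uschendorf, \emph{Convergence of the iterative proportional fitting procedure}, Ann. Statist. 23 (1995).

\bibitem{RS} L. R\"uschendorf and T. Sei, \emph{On optimal stationary couplings between stationary processes}, Electron. J. Probab. 17 (2012).

\bibitem{SBM} A. Spantini, D. Bigoni and Y. Marzouk, \emph{Inference via low-dimensional couplings}, J. Mach. Learn. Res. 19 (2018).

\bibitem{Vald} S.~I. Valdimarsson, \emph{On the Hessian of the optimal transport potential}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 6 (2007).

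\end{thebibliography}

\end{document}
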